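\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\les}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\supp}{supp}

\title[Arbitrary Initial Position]{Global Solutions with Arbitrary Initial Position for Supercritical Wave Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every smooth function on $\R^3$ is the initial position of a classical solution of
$$
u_{tt}-\Delta u\pm|u|^Nu=0,\qquad 2<N<\infty,
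$$
that is global forward in time. No smallness, symmetry, or decay is needed.

The data of scattering solutions defined for all $t\in\R$ are dense in $H^s\times H^{s-1}$ for $s<1/2-1/N$. These solutions are themselves dense in $L^q_{loc}(\R^{3+1})$ exactly when $q<N+1$. Their initial positions exhaust $C_c^\infty(\R^3)$ if and only if the equation is defocusing.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the main results}
We study real-valued solutions of the Cauchy problem in $\R^{3+1}$
\begin{equation}\label{eq}
u_{tt}-\Delta u+\mu|u|^Nu=0,\qquad u(0)=u_0,\quad u_t(0)=u_1.
\end{equation}
Throughout, $N>2$ is a real number and $\mu=1$ (defocusing case) or $\mu=-1$ (focusing case).

The dilations $u\mapsto\lambda^{2/N}u(\lambda t,\lambda x)$ preserve the equation. They also preserve the $\dot H^{s_c}$ and $L^{p_c}$ norms of $u_0$, where $s_c=3/2-2/N$ and $p_c=3N/2$. The conserved energy
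$$
E[u]=\int_{\R^3}\frac12u_t^2+\frac12|\nabla u|^2+\frac{\mu}{N+2}|u|^{N+2}\,dx
$$
lies below the critical regularity when $N>4$, which is the supercritical range.

The main result of Beceanu and Soffer \cite{BS1} is that, for even $N>2$, there are solutions of (\ref{eq}), global forward in time, for which $\|u_0\|_{L^{p_c}}$ is as large as one likes. Their $u_0$ is radial and concentrated on a thin spherical shell. We show that $u_0$ can be any smooth function.

\begin{definition}
A $C^2$ solution of (\ref{eq}) is a \emph{forward solution} if it is defined for all $t\ge0$, and an \emph{eternal solution} if it is defined for all $t\in\R$. It is \emph{dispersive} if $u_0,u_1\in C_c^\infty(\R^3)$ and, on its whole domain,
\begin{equation}\label{decay}
|u(t,x)|\le C\jb{|t|+|x|}^{-1}\jb{|t|-|x|}^{1-N}.
\end{equation}
\end{definition}

A dispersive solution has finite $\jb x^{-1}L^\infty_{t,x}\cap\jb x^{-1}L^\infty_xL^1_t$ norm, which is the bound obtained in \cite{BS1}. It also satisfies $u\in L^{2N}_{t,x}$ and $|u|^Nu\in L^1_tL^2_x$, so it scatters in $\dot H^1\times L^2$.

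\begin{theorem}[Main result]\label{main}
Let $N>2$ and $\mu=\pm1$. For every $u_0\in C^\infty(\R^3)$ there exists $u_1\in C^\infty(\R^3)$ such that (\ref{eq}) has a forward solution.

If $u_0$ has compact support, then $u_1$ can be chosen with support in any given neighborhood of $\supp u_0$, and so that the solution is dispersive.
\end{theorem}

The velocity can also be prescribed, up to a small error in a weak norm. So can the entire evolution.

\begin{theorem}\label{density}
Let $N>2$, $\mu=\pm1$, $0\le s<1/2-1/N$, and $1\le q<N+1$. For any $u_0,u_1\in C_c^\infty(\R^3)$ and any $Z\in L^q_{loc}(\R^{3+1})$, there are dispersive eternal solutions $u^n$ such that
$$
\|u^n(0)-u_0\|_{L^\infty\cap H^s}+\|u^n_t(0)-u_1\|_{H^{s-1}}\to0,\qquad u^n\to Z\ \text{ in }L^q_{loc}.
$$
If we ask only for dispersive forward solutions, converging to $Z$ on $t\ge0$, then we can also have either $u^n(0)=u_0$ for all $n$, or $u^n_t(0)=u_1$ for all $n$.
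\end{theorem}

In particular, focusing blow-up from $C_c^\infty$ data can always be prevented, in both time directions, by an arbitrarily small change of the data in these norms.

Whether Theorem \ref{main} holds in both time directions at once depends on the sign.

\begin{theorem}\label{twosided}
Let $N>2$.

i. If $\mu=1$, every $u_0\in C_c^\infty(\R^3)$ is the initial position of a dispersive eternal solution.

ii. If $\mu=-1$ and $u_0$ equals a sufficiently large constant on $B(0,1)$, then there is no $u_1$ for which (\ref{eq}) has a $C^2$ solution on $[-1,1]\times\R^3$.
\end{theorem}

\begin{remark}[Sharpness]
1. The range $q<N+1$ is optimal. If $u^n\to Z$ in $L^{N+1}_{loc}$, then the nonlinear term converges in $L^1_{loc}$, so $Z$ must be a weak solution.

2. In the focusing case, Theorem \ref{density} is false for $s=1$. Indeed, by Fatou's lemma, $E<0$ is an open condition on $C_c^\infty$ data in the $H^1\times L^2$ topology. Such data have no forward solution, by Levine's theorem \cite{Lev}. We do not claim that $1/2-1/N$ is the best exponent.
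\end{remark}

\subsection{Large solutions}
Much of \cite{BS1} is concerned with what it should mean for a global solution to be large. The shells used there are large in $L^{p_c}$, but the proof needs them to be small in $L^{N+1}$. By Theorem \ref{main}, no property of a smooth $u_0$ stands in the way of forward global existence. By Theorem \ref{density}, the solution can moreover be close to any given function on any compact subset of space-time.

The idea is to manufacture an external force out of the initial data. If we cut off the local solution in time, we get a global function that solves the equation with a compactly supported force $S$. We then add to the data many spherical free waves of frequency $k\gg1$, which focus at points spread over $\supp S$. At its focus each wave has a large amplitude, slightly below the critical size $k^{2/N}$. It crosses the focus almost linearly, but through the nonlinear term it leaves a small point source behind. For suitable random amplitudes, the waves cancel each other while the point sources add up to $S$.

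This method has limits. The velocity $u_1$ is not radial, even if $u_0$ is, and its energy is very large. We do not reproduce the pointwise lower bound on $\sup_tu$ stated in \cite{BS1}. Nor do we decide whether, in the defocusing case with $N>4$, \emph{every} choice of $u_1$ gives a global solution.

\subsection{History of the problem}
Small data global existence goes back to John \cite{John}, whose weighted pointwise estimates we use. For large data, the defocusing equation is globally regular when $N\le4$; see Grillakis \cite{Gri} and the account in \cite{Sog}. For $N>4$, Kenig--Merle \cite{KM} and Killip--Visan \cite{KV} proved global existence and scattering under an a priori bound on the critical Sobolev norm.

Real-valued defocusing blow-up was recently found by Cadiot--Ionescu--Palasek \cite{CIP} in high dimensions, and by Shao--Wei--Zhang \cite{SWZ} in every dimension $d\ge4$ for large odd powers. To our knowledge the question is open in dimension three.

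Special families of large global solutions were constructed by Krieger--Schlag \cite{KS}, Beceanu--Soffer \cite{BS1}, and Luk--Oh--Yang \cite{LOY}, all under radial symmetry. Others were obtained in \cite{BS2} by comparison with positive solutions. The latest result we know is that of Dong--Wyatt--Zhao \cite{DWZ}, for $N>4$ and without symmetry. Their data are sums of a widely spread piece and a short pulse. They are large in every $\dot H^s$, $s\ge0$, but small in $L^{p_c}$. In each of these works the initial position is subject to a size condition or has a special form.

Our proof borrows several ideas. From \cite{BS1} comes the observation that the Duhamel term of a tall, thin wave can be controlled in a weighted supremum norm. That term is made negligible in \cite{BS1}, whereas here a sum of such terms drives the solution. The passage of one spherical pulse through its focus was studied by Carles--Rauch \cite{CR}. Interactions of high frequencies that produce low ones underlie the ill-posedness argument of Bejenaru--Tao \cite{BT} and the control method of Agrachev--Sarychev \cite{AS}. The use of random data to gain integrability is familiar from Burq--Tzvetkov \cite{BuTz}, and the appearance of an effective term from many small defects from Cioranescu--Murat \cite{CM}. Finally, Theorem \ref{density} resembles the h-principles surveyed in \cite{DS}, although its solutions are classical and are determined by their data.

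After fixing notation, we build the free waves in Section \ref{free} and use them to remove a force in Section \ref{existence}. The three theorems are proved in Section \ref{proofs}.

\section{Notations}
We write $X=(t,x)$, $r=|x|$, $\jb y=(1+|y|^2)^{1/2}$, $\Box=\partial_t^2-\Delta$, and $f(u)=|u|^Nu$. Also,
$$
u[0]=(u(0),u_t(0)),\qquad \check u(t,x)=u(-t,x).
$$
Balls $B(x,R)$ are closed, and $\Gamma_R=\{t\ge0,\ |x|\le t+R\}$.

A \emph{free wave} is a solution of $\Box\ell=0$ with data in $C_c^\infty\times C_c^\infty$. If the data are supported in $B(0,R)$, then $\ell$ is $O(\jb t^{-1})$ and is supported in $||t|-r|\le R$.

The retarded solution operator and the Duhamel operator are
$$
\cE F(t,x)=\int_{\R^3}\frac{F(t-|x-y|,y)}{4\pi|x-y|}\,dy,\qquad KF=\cE(\one_{t\ge0}F).
$$
Both have nonnegative kernels, and $K$ preserves support in $\Gamma_R$.

We fix $s\in[0,1/2-1/N)$ and exponents
\begin{equation}\label{exponents}
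\frac{1+2s}{N-1}<a<\frac2N,\qquad \max(3,N)<p<N+1,\qquad \frac3{N+1}<\gamma<1.
\end{equation}
These ranges are nonempty. We use the weights
$$
w=\jb t^{-\gamma},\qquad b(X)=\jb{|t|+r}^{-1}\jb{|t|-r}^{2-p}.
$$
Both are at most $1$. Since $p>3$, $b\in L^p(\R^{3+1})$.

Constants implied by $\les$ do not depend on the large parameter $k$, unless we say otherwise. The symbol $o(1)$ denotes a quantity independent of $X$ that tends to zero as $k\to\infty$.

\section{Concentrating states for the free flow}\label{free}
We begin with two estimates in the style of \cite{John}. For radial $F\ge0$, written as a function of $(t',\varrho)$, the reduction to one dimension gives
\begin{equation}\label{radial}
\cE F(t,r)=\frac1{4r}\int_{t-r}^{t+r}\int_{-\infty}^{t-r}\varrho F\,d\alpha\,d\beta,\qquad \alpha=t'-\varrho,\quad\beta=t'+\varrho.
\end{equation}
For $\nu>1$ and $0\le\beta_1<\beta_2$ we also have the elementary bound
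\begin{equation}\label{average}
\frac1{\beta_2-\beta_1}\int_{\beta_1}^{\beta_2}\jb\beta^{-\nu}d\beta\les\jb{\beta_2}^{-1}\jb{\beta_1}^{1-\nu}.
\end{equation}

\begin{lemma}\label{kernel}
If $F$ is supported in $\Gamma_R$, then
\begin{equation}\label{Kbound}
|KF(t,x)|\le C_R\jb t^{-1}\int_0^t\jb{t'}^2\|F(t')\|_{L^\infty}\,dt'.
\end{equation}
In particular, $K(\one_{\Gamma_R}w^{N+1})\les\jb t^{-1}$. Furthermore, $\cE(b^p)\les b$ on $\R^{3+1}$.
\end{lemma}

\begin{proof}
$KF(t,x)$ is the integral over $t'\in[0,t]$ of $t-t'$ times the mean of $F(t')$ on the sphere $|y-x|=t-t'$. The part of this sphere inside $B(0,t'+R)$ has area at most $4\pi(t'+R)^2$. So the integrand is at most $\|F(t')\|_{L^\infty}$ times
$$
\min\big(t-t',\,(t'+R)^2/(t-t')\big)\le C_R\jb{t'}^2\jb t^{-1}.
$$
This is (\ref{Kbound}). The second claim follows from $\gamma(N+1)>3$.

For the third, use (\ref{radial}). Since $p>3$,
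$$
\varrho\,b^p\le W(\alpha,\beta):=\jb{\max(|\alpha|,|\beta|)}^{1-p}\jb{\min(|\alpha|,|\beta|)}^{-p}.
$$
The function $W$ is symmetric and $\int_\R W\,d\alpha\les\jb\beta^{1-p}$. If $|t|\ge r$, the claim follows from (\ref{average}) with $\nu=p-1$. If $|t|<r\le1$, then $\cE(b^p)\les1\les b$. If $|t|<r$ and $r>1$, we integrate first in $\beta$ and get
$$
\cE(b^p)\les r^{-1}\int_{-\infty}^{t-r}\jb\alpha^{1-p}d\alpha\les r^{-1}\jb{r-t}^{2-p}\les b.\qedhere
$$
\end{proof}

The building block is a free wave on which the nonlinearity has nonzero integral.

\begin{lemma}\label{profile}
There is a free wave $\phi$ with $|\phi|+|\nabla_{t,x}\phi|\les b$ and $\int_{\R^{3+1}}f(\phi)\,dX=1$.
\end{lemma}

\begin{proof}
For $g\in C_c^\infty(\R)$ let $\phi_g=(g(t+r)-g(t-r))/r$. This is a free wave that obeys the pointwise bounds. By homogeneity it suffices to find $g$ with $\int f(\phi_g)\ne0$.

Suppose there is none. Differentiating in $g$, we get $\int|\phi_g|^N\phi_\psi=0$ for all $g,\psi\in C_c^\infty(\R)$. Take $g\not\equiv0$ supported in $[-1,1]$. For $M\ge3$, take $\psi$ odd, nonnegative on $[0,\infty)$, and equal to the identity on $[-M,M]$. Then $\phi_\psi=2$ where $|t|+r\le M$. On the rest of $\supp\phi_g$ we have $||t|-r|\le1$, $r\ge(M-1)/2$, and $\phi_\psi\ge-1/r$. Therefore
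$$
0=\int|\phi_g|^N\phi_\psi\ge2\int_{|t|+r\le M}|\phi_g|^N-C_g\int_{(M-1)/2}^\infty r^{1-N}dr.
$$
Since $N>2$, the right side is positive for large $M$, a contradiction.
\end{proof}

Now fix a force $S\in C_c((0,\infty)\times\R^3)$ and a compact interval $I\subset(0,\infty)$, of positive length, that contains its time support. Let
$$
D(S)=\bigcup_{(t,y)\in\supp S}B(y,t).
$$
For a large integer $k$ set
\begin{gather*}
A=k^a,\qquad \eta=A^Nk^{-2},\qquad h=(A^{N+1}k^{-4})^{1/3},\\
\rho=kh,\qquad\sigma=(kA^{1-N})^{1/2},\qquad L=(\log k)^2.
\end{gather*}
Here $A$ is the amplitude of a wave at its focus, $\eta$ measures its self-interaction, and $h$ is the spacing of the foci. By (\ref{exponents}), each of $\eta$, $h$, $\rho^{-1}$, $\sigma k^s$, and $kh^3$ is a negative power of $k$. Moreover,
\begin{equation}\label{relations}
h^3=\eta Ak^{-2},\qquad \sigma^2=A^2k^{-3}h^{-3},\qquad A/k\le\sigma.
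\end{equation}

For $j\in\Z^3$ let $x_j=hj$ and $Q_j=x_j+[-h/2,h/2)^3$. Define $j(x)$ by $x\in Q_{j(x)}$. Let $J$ be the set of $j$ for which $x_j$ lies in a fixed ball, large enough that the corresponding cubes cover the spatial support of $S$. Then $\#J\les h^{-3}$.

Take independent random variables $\tau_j,\xi_j$, $j\in J$. Each $\tau_j$ is uniform on $I$. Each $\xi_j$ equals $2c_N$ with probability $1/3$ and $-c_N$ with probability $2/3$, where $c_N>0$ is chosen so that
$$
\E\,\xi_j=0,\qquad \E f(\xi_j)=1.
$$
Define the bounded function $\Theta$ by $f(\Theta)=-\mu|I|S$. Fix $\chi\in C_c^\infty(\{|X|<1/2\})$ with $0\le\chi\le1$ and $\chi=1$ for $|X|\le1/4$. With $Y_j=(\tau_j,x_j)$, set
\begin{align*}
\phi_j(X)&=\xi_j\,\Theta(Y_j)\,A\,\phi(k(X-Y_j)),& V&=\sum_j\phi_j,\\
G_j(X)&=f(\phi_j(X))\,\chi((X-Y_j)/h),& G&=\sum_jG_j,\\
b_j(X)&=A\,b(k(X-Y_j)),& m&=\max_jb_j.
\end{align*}
We put $\phi_j=G_j=b_j=0$ for $j\notin J$, and $m'(X)=\max_{j\ne j(x)}b_j(X)$.

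Then $V$ is a free wave whose data are supported within distance $O(1/k)$ of $D(S)$. Each $G_j$ is supported in $(0,\infty)\times Q_j$. Also $|\phi_j|\les b_j\le A$ and
\begin{equation}\label{second}
m'\le\min(m,2A/\rho).
\end{equation}
Rescaling the last estimate of Lemma \ref{kernel} gives
\begin{equation}\label{response}
\cE(b_j^{N+1})\le\cE(A^{N+1-p}b_j^p)\les\eta\,b_j.
\end{equation}

Let $d_j$ be the distance from $X$ to $I\times\{x_j\}$. Since $p-2>1$, integration in $\tau_j$ gives
\begin{equation}\label{onemoment}
\E\,b_j^\nu\les A^\nu k^{-1}\jb{kd_j}^{-\nu},\qquad\nu=1,2.
\end{equation}
We have $d_j\ge|x-x_j|$, and $d_j\gtrsim|t|$ for large $|t|$. Hence $\sum_{j\ne j(x)}d_j^{-\nu}\les h^{-3}\jb t^{-\nu}$. By (\ref{relations}),
\begin{equation}\label{moments}
\E\,b_{j(x)}\les\sigma\jb t^{-1},\qquad \sum_j\E\,b_j\les\eta^{-1}\jb t^{-1},\qquad\sum_{j\ne j(x)}\E\,b_j^2\les\sigma^2\jb t^{-2}.
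\end{equation}

\begin{lemma}\label{concentration}
For $j\in J$ let $Z_j(X)$ be a function of $X$, $\tau_j$, $\xi_j$. Assume that $|Z_j|\les b_j$ and that the Lipschitz constant of $Z_j$ in $X$ is $\les kA$. Then, with probability tending to $1$, for all $X\in\R^{3+1}$,
$$
\Big|\sum_{j\ne j(x)}(Z_j-\E Z_j)\Big|\les L(m'+\sigma w),\qquad\Big|\sum_j(Z_j-\E Z_j)\Big|\les L(m+\sigma w).
$$
\end{lemma}

\begin{proof}
The second bound follows from the first and (\ref{moments}). In the rest of the proof, sums run over $j\ne j(x)$.

If $\zeta_j$ are independent and $|\zeta_j|\le1$, then $e^y\le1+y+y^2$ for $|y|\le1$ gives $\E e^{\pm(\zeta_j-\E\zeta_j)}\le e^{\E\zeta_j^2}$. Hence
\begin{equation}\label{bernstein}
\mathbb P\Big(\Big|\sum(\zeta_j-\E\zeta_j)\Big|>L\Big)\le2\exp\Big(\sum\E\zeta_j^2-L\Big).
\end{equation}
Fix $X$ and let $\lambda=\sigma w$, so that $\sum\E b_j^2\les\lambda^2$. Apply (\ref{bernstein}) to $Z_j\one_{b_j\le\lambda}/(C\lambda)$ and to $\one_{b_j>\lambda}$. Outside an event of probability $O(e^{-L})$, the centered sum of the $Z_j\one_{b_j\le\lambda}$ is $O(L\lambda)$, and only $O(L)$ indices have $b_j>\lambda$. These indices contribute $O(Lm')$ to $\sum Z_j$. Finally,
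$$
\sum\E\big(|Z_j|\one_{b_j>\lambda}\big)\les\lambda^{-1}\sum\E b_j^2\les\lambda.
$$
This proves the first bound at the point $X$.

Let $C_1$ be a large constant. For $|X|>k^{C_1}$ and every realization,
$$
\sum(|Z_j|+\E|Z_j|)\les h^{-3}|X|^{-1}\le\sigma w,
$$
because $\gamma<1$. In the ball $|X|\le k^{C_1}$, choose $k^{O(1)}$ points such that every $X$ is within $k^{-C_2}$ of one of them that has the same $j(x)$. Since $k^{O(1)}e^{-L}\to0$, the bound holds at all these points with probability tending to $1$. On each set $\R\times Q_j$, the sum and $m'$ have Lipschitz constants $k^{O(1)}$, while $\sigma w\ge k^{-O(1)}$ in the ball. So for $C_2$ large the bound extends to the whole ball.
\end{proof}

\begin{proposition}\label{waves}
For every large $k$ one can choose the $\tau_j,\xi_j$ so that, on $\R^{3+1}$,
\begin{gather}
|V-\phi_{j(x)}|\les L(m'+\sigma w),\qquad |V|\les L(m+\sigma w),\label{Vbound}\\
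\cE(A^{N+1-p}m^p)\les w+L\eta m,\label{mbound}\\
|\cE(G+\mu S)|\le o(1)w+CL\eta m.\label{force}
\end{gather}
In addition, as $k\to\infty$,
\begin{equation}\label{small}
\sup_{t\ge0,\,x}\frac{|\check V|}{w}\to0,\qquad\|V[0]\|_{H^s\times H^{s-1}}\to0,\qquad L\|m\|_{L^p(\R^{3+1})}\to0.
\end{equation}
\end{proposition}

\begin{proof}
We show that each claim holds with probability tending to $1$.

Lemma \ref{concentration} with $Z_j=\phi_j$ gives (\ref{Vbound}), since $\E\phi_j=0$. With $Z_j=b_j$ it gives, by (\ref{moments}),
$$
\eta\sum_jb_j\les w+L\eta m.
$$
As $m^p\le\sum_jb_j^p$, (\ref{mbound}) now follows from (\ref{response}).

Next, $|G_j|+k^{-1}|\nabla_{t,x}G_j|\les b_j^{N+1}$. By (\ref{response}), the lemma applies to $Z_j=\eta^{-1}\cE G_j$ and gives
$$
|\cE G-\E\,\cE G|\les L\eta(m+\sigma w).
$$
Both $\E\,\cE G$ and $\cE S$ are $O(\jb t^{-1})$, by (\ref{moments}) and (\ref{Kbound}). Since $\gamma<1$, (\ref{force}) will follow once we show that $\E\,\cE G\to-\mu\,\cE S$ uniformly. Set
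$$
F_k(X)=k^4f(\phi(kX))\chi(X/h),\qquad\Pi(X;y)=\frac{S(t-|x-y|,y)}{4\pi|x-y|}.
$$
The function $F_k$ is supported in $|X|\le h/2$ and is bounded in $L^1$. Also $\int F_k\to1$, because $\rho\to\infty$. Since $A^{N+1}=h^3k^4$,
$$
G_j=-\mu|I|f(\xi_j)S(Y_j)\,h^3F_k(\cdot-Y_j),\qquad\text{so}\qquad \E\,\cE G_j=-\mu h^3\,F_k*\Pi(\cdot\,;x_j).
$$
On the other hand, $\cE S(X)=\sum_{j\in J}\int_{Q_j}\Pi(X;y)\,dy$.

Fix $\delta>0$ and take $k$ so large that $h<\delta/4$. By (\ref{response}) and (\ref{onemoment}), the indices with $|x-x_j|\le\delta$ contribute $O(kh^3+\delta^2)$ to $\E\,\cE G$. They contribute $O(\delta^2)$ to $\cE S$. The function $\Pi$ is bounded and uniformly continuous on $|x-y|\ge\delta/2$. Hence, uniformly over the remaining indices and over $X$,
$$
h^3F_k*\Pi(\cdot\,;x_j)(X)-\int_{Q_j}\Pi(X;y)\,dy=o(h^3).
$$
Summing over $j$, and letting $k\to\infty$ and then $\delta\to0$, we obtain the uniform convergence. This proves (\ref{force}).

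For $t\le0$ we have $|t-\tau_j|\gtrsim\jb t$, so $m\les Ak^{-1}\jb t^{-1}\le\sigma w$. With (\ref{Vbound}), this gives the first limit in (\ref{small}), and in particular $\|V(0)\|_{L^2}\to0$. The $\phi_j[0]$ are independent and have mean zero, and the free flow conserves the $\dot H^s\times\dot H^{s-1}$ norm. Therefore
$$
\E\|V[0]\|^2_{\dot H^s\times\dot H^{s-1}}\les h^{-3}A^2k^{2s-3}=\sigma^2k^{2s}\to0.
$$
Markov's inequality gives the second limit. The third follows from
$$
\int m^p\le\sum_j\int b_j^p\les h^{-3}A^pk^{-4}=A^{p-N-1}.\qedhere
$$
\end{proof}

From now on such a choice is fixed for each large $k$. We call $V=V_k$ the \emph{wave associated with} $S$.

\section{Existence results}\label{existence}
Since $f\in C^2$ and $f(0)=0$, the classical local theory applies; see \cite[Chapter I]{Sog}.

\begin{proposition}\label{local}
For $u_0,u_1\in C_c^\infty$, equation (\ref{eq}) has a unique maximal $C^2$ solution on a time interval $(T_-,T_+)\ni0$. If $T_+<\infty$, then $u$ is unbounded on $[0,T_+)\times\R^3$. Solutions whose data agree on $B(x_0,r_0)$ agree for $|x-x_0|+|t|\le r_0$, wherever both exist. For $t\ge0$ we have $u=\ell-\mu Kf(u)$, where $\ell$ is the free wave with the same data.
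\end{proposition}

\begin{lemma}\label{upgrade}
A forward solution with $C_c^\infty$ data and $|u|\le Cw$ is dispersive.
\end{lemma}

\begin{proof}
The solution is supported in some $\Gamma_R$, where $\jb t\sim\jb{t+r}$. By Lemma \ref{kernel}, the bound
$$
|u|\les\jb{t+r}^{-1}\jb{t-r}^{-\nu}
$$
holds with $\nu=0$. If it holds for some $\nu\ge0$, $\nu\ne1$, then $\varrho|f(u)|\les\jb\beta^{-N}\jb\alpha^{-\nu}\one_{\alpha\ge-R}$. By (\ref{radial}) and (\ref{average}),
$$
|Kf(u)|\les\jb{t+r}^{-1}\jb{t-r}^{1-N+\max(1-\nu,0)}.
$$
The free part is $O(\jb t^{-1})$ and is supported in $|t-r|\le R$. So $\nu$ can be replaced by $\min(\nu+N-2,N-1)$. After finitely many steps, decreasing $\nu$ slightly if it equals $1$, we reach $\nu=N-1$.
\end{proof}

The next proposition says that adding $V_k$ to the data has the same effect as applying the force $S$.

\begin{proposition}\label{removal}
For any $R,M\ge1$ there are $\epsilon_0,C_0>0$ with the following property. Let $S\in C_c((0,\infty)\times\R^3)$ satisfy $D(S)\subset B(0,R-1)$, let $V_k$ be the associated wave, and let $0<\epsilon\le\epsilon_0$. Let $k\ge k_0(R,M,S,\epsilon)$.

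Suppose that $\ell$ is a free wave with data supported in $B(0,R)$. Suppose that $z$ is continuous on $t\ge0$, is supported in $\Gamma_R$, and satisfies
\begin{equation}\label{approx}
|z|\le Mw,\qquad\big|z-\ell-K(S-\mu f(z))\big|\le\epsilon w.
\end{equation}
Then (\ref{eq}) has a dispersive forward solution $u$ with $u[0]=\ell[0]+V_k[0]$, and
\begin{equation}\label{close}
|u-z-V_k|\le C_0\epsilon w+\eta^{1/2}m.
\end{equation}
\end{proposition}

\begin{proof}
Put $\cN=w^{N+1}+A^{N+1-p}m^p$. By Lemma \ref{kernel} and (\ref{mbound}),
\begin{equation}\label{KN}
K(\one_{\Gamma_R}\cN)\les w+L\eta m.
\end{equation}
Call a function \emph{negligible} if it is $O(k^{-c}\cN)$ for some $c>0$. This property is unaffected by powers of $L$. The functions
\begin{equation}\label{list}
\sigma w^{N+1},\qquad\eta^{1/2}m^{N+1},\qquad m^N\min(m,A/\rho),\qquad mw^N,\qquad m^Nw
\end{equation}
are negligible. For the first this is clear, and for the second we use $m\le A$. The third is at most $m^p(A/\rho)^{N+1-p}$, since $N<p<N+1$. For the last two, let $\theta=A^{(p-N-1)/(p+1)}$. Where $m\le\theta w$, they are at most $\theta w^{N+1}$. Elsewhere, since $w\le1$, they are at most $\theta^{-p}m^p=\theta A^{N+1-p}m^p$.

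For $\Lambda>0$ to be chosen, define
$$
\omega(t)=w(t)\exp\Big(\Lambda\int_0^t\jb{t'}^2w(t')^{N+1}dt'\Big).
$$
The integral is bounded, so $w\le\omega\le C_\Lambda w$. By (\ref{Kbound}),
\begin{equation}\label{gronwall}
K(\one_{\Gamma_R}w^N\omega)\le C_R\Lambda^{-1}\omega.
\end{equation}
Set $\epsilon_0=1/(4C_\Lambda)$ and $C_0=4C_\Lambda$, so that $4\epsilon\omega\le w$.

Let $u$ be the maximal solution with data $\ell[0]+V[0]$, and let $y=u-z-V$. For $t\ge0$ and large $k$, the functions $u$, $V$, $G$, $y$ are all supported in $\Gamma_R$. By (\ref{approx}),
\begin{equation}\label{yeq}
|y|\le\epsilon w+|\cE(G+\mu S)|+K|f(u)-f(z)-G|.
\end{equation}
Assume that on $[0,T]\times\R^3$, with $T<T_+$,
\begin{equation}\label{bootstrap}
|y|\le4\epsilon\omega+\eta^{1/2}m.
\end{equation}
Then $|z|+|y|\le(M+1)w+\eta^{1/2}m$. We write $f(u)-f(z)-G=F_1+F_2+F_3$, where
$$
F_1=f(z+y)-f(z),\qquad F_2=f(V+z+y)-f(V)-f(z+y),\qquad F_3=f(V)-G.
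$$

First, with $C_M$ depending only on $M$ and $N$,
$$
|F_1|\le(N+1)(|z|+|y|)^N|y|\le C_M\big(4\epsilon w^N\omega+mw^N+m^Nw+\eta^{1/2}m^{N+1}\big).
$$
The last three terms are negligible.

Second, $|f(V+v)-f(V)-f(v)|\les|V|^N|v|+|V||v|^N$ for all real $v$. By (\ref{Vbound}),
$$
|F_2|\les L^N(m+\sigma w)^N(w+\eta^{1/2}m)+L(m+\sigma w)(w+\eta^{1/2}m)^N.
$$
This is negligible by (\ref{list}).

Third, fix $X$ and let $j=j(x)$, so that $G(X)=G_j(X)$. By (\ref{Vbound}),
$$
|f(V)-f(\phi_j)|\les L^{N+1}(m+\sigma w)^N(m'+\sigma w),
$$
which is negligible by (\ref{second}) and (\ref{list}). The difference $f(\phi_j)-G_j$ vanishes unless $|X-Y_j|\ge h/4$, and then $b_j\le4A/\rho$. So it is $O(m^N\min(m,A/\rho))$, and $F_3$ is negligible.

Choose $\Lambda=4C_MC_R$, which does not depend on $S$. Inserting these bounds in (\ref{yeq}) and using (\ref{force}), (\ref{KN}), and (\ref{gronwall}), we get
$$
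|y|\le\epsilon w+\epsilon\omega+o(1)w+CL\eta m\le3\epsilon\omega+\tfrac12\eta^{1/2}m
$$
for large $k$. This is at most $3/4$ of the right side of (\ref{bootstrap}).

At $t=0$ we have $|y|\le\epsilon w$. All the functions involved are continuous, and $y$ has compact support on bounded time intervals. Hence (\ref{bootstrap}) holds on all of $[0,T_+)$, which gives (\ref{close}). For fixed $k$, both $m$ and $V$ are $O(\jb t^{-1})$, so $|u|\le C_kw$. Thus $T_+=\infty$ by Proposition \ref{local}, and $u$ is dispersive by Lemma \ref{upgrade}.
\end{proof}

\section{Proof of the main results}\label{proofs}
Fix $\chi_0\in C_c^\infty((-2,2))$ with $\chi_0=1$ on $[-1,1]$. We shall use the identities
\begin{equation}\label{reflect}
(V-\check V)[0]=(0,2V_t(0)),\qquad(V+\check V)[0]=(2V(0),0).
\end{equation}
By (\ref{small}), $\check V_k=o(1)w$ on $t\ge0$. So a reflected wave can be added to $\ell$ at no cost in (\ref{approx}), once $k$ is large.

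\begin{proof}[Proof of Theorem \ref{main}]
We first prove the following claim. Let $u^*$ be a dispersive forward solution, let $v_0\in C_c^\infty$, and let $\Omega$ be an open set containing $\Sigma:=\supp(v_0-u^*(0))$. Then there is a dispersive forward solution $u$ with
$$
u(0)=v_0,\qquad u_t(0)-u^*_t(0)\in C_c^\infty(\Omega).
$$

Let $v$ be the local solution and $\ell_0$ the free wave with data $(v_0,u_t^*(0))$. For small $T>0$ set, on $t\ge0$,
$$
z=u^*+\chi_0(t/T)(v-u^*),\qquad S=\Box z+\mu f(z).
$$
Then $z\in C^2$ and $z=\ell_0+K(S-\mu f(z))$. Moreover, $z$ is supported in some $\Gamma_R$ and $|z|\le Mw$ for some $M$. The force $S$ is continuous. By finite speed of propagation, it vanishes unless $T\le t\le2T$ and $\operatorname{dist}(x,\Sigma)\le2T$. So $D(S)\subset\Omega$ if $T$ is small.

Enlarge $R$ if necessary, and apply Proposition \ref{removal} with $\epsilon=\epsilon_0$, $\ell=\ell_0-\check V_k$, and $k$ large. By (\ref{reflect}), the resulting solution has data $(v_0,\,u_t^*(0)+2\partial_tV_k(0))$. The added velocity is supported in $\Omega$, and the claim follows.

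The case $u^*=0$ is the theorem for compactly supported $u_0$. For general $u_0$, take $\psi_n\in C_c^\infty$ with $\psi_n=1$ on $B(0,n)$. Let $u^1$ be a dispersive forward solution with $u^1(0)=\psi_1u_0$. Obtain $u^{n+1}$ from the claim, with
$$
u^*=u^n,\qquad v_0=\psi_{n+1}u_0,\qquad\Omega=\{|x|>n-1\}.
$$
The data of $u^{n+1}$ and $u^n$ agree on $B(0,n-1)$, so these solutions agree for $|x|+t\le n-1$. The sequence is therefore eventually constant on every compact set. Its limit is a forward solution with smooth data and $u(0)=u_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{density}]
Choose $p>q$ in (\ref{exponents}). By a diagonal argument, it suffices to fix $\delta>0$ and a compact set $\mathcal C\subset\R^{3+1}$, and to find one solution for which the error in the data and the error in $L^q(\mathcal C)$ are at most $3\delta$.

Choose $\tilde Z\in C_c^\infty(\{t\ne0\})$ with $\|\tilde Z-Z\|_{L^q(\mathcal C)}<\delta$. Let $v$ be the local solution and $\ell_0$ the free wave with data $(u_0,u_1)$. For small $T$, the function
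$$
z=\chi_0(t/T)v+\tilde Z\in C^2_c(\R^{3+1})
$$
satisfies $\|z-Z\|_{L^q(\mathcal C)}<2\delta$. It equals $v$ near $t=0$, so $S=\Box z+\mu f(z)$ belongs to $C_c(\{t\ne0\})$.

Let $V_k^+$ and $V_k^-$ be the waves associated with $\one_{t>0}S$ and $\one_{t>0}\check S$. Let $u$ be the solution with data
$$
u[0]=(\ell_0+V_k^++\check V_k^-)[0].
$$
Fix a small $\epsilon>0$. For large $k$, Proposition \ref{removal} applies to $z$, with force $\one_{t>0}S$ and $\ell=\ell_0+\check V_k^-$. This controls $u$ on $t\ge0$. It also applies to $\check z$, with force $\one_{t>0}\check S$ and $\ell=\check\ell_0+\check V_k^+$. This controls $\check u$ on $t\ge0$. Thus $u$ is eternal and dispersive.

By (\ref{close}), (\ref{Vbound}), and (\ref{small}),
$$
\|u-z\|_{L^q(\mathcal C)}\le C_{\mathcal C}\,C_0\epsilon+o(1).
$$
By (\ref{small}), $u[0]\to(u_0,u_1)$ in $(L^\infty\cap H^s)\times H^{s-1}$. Taking $\epsilon$ small and then $k$ large proves the first statement. For the second, replace $\check V_k^-$ by $-\check V_k^+$ or by $\check V_k^+$, argue on $t\ge0$ only, and use (\ref{reflect}).
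\end{proof}

For the last theorem we split $u$ into its even and odd parts in time. The odd part acts on the even part as a potential: for real $e$ and $v$,
\begin{equation}\label{H}
\frac{f(e+v)+f(e-v)}2=e\,H(e,v),\qquad H(e,v):=\frac{N+1}2\int_{-1}^1|v+\theta e|^Nd\theta.
\end{equation}
The function $H$ is continuous, and it is even and strictly convex in $v$. As $v$ goes from $0$ to $\infty$, it increases strictly from $|e|^N$ to $\infty$.

\begin{proof}[Proof of Theorem \ref{twosided}]
\emph{Part ii.} Suppose that $u$ is a $C^2$ solution on $[-1,1]\times\R^3$ with $u_0=\lambda>0$ on $B(0,1)$. Let $e=(u+\check u)/2$ and $v=(u-\check u)/2$. Then $\Box e=eH(e,v)$ and $e[0]=(u_0,0)$. Hence
$$
e=\lambda+K(eH(e,v))\qquad\text{for }t\ge0,\ |x|+t\le1.
$$
The function $n(t)=\min_{|x|\le1-t}e(t,x)$ is continuous. As long as it stays positive, $H\ge|e|^N$ gives
$$
n(t)\ge\lambda+\int_0^t(t-t')\,n(t')^{N+1}dt'.
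$$
So it does stay positive, and this inequality holds on $[0,1]$. Therefore $n$ dominates the solution of $y''=y^{N+1}$, $y(0)=\lambda$, $y'(0)=0$. That solution blows up at a time $C_N\lambda^{-N/2}$, which is less than $1$ for large $\lambda$. This is a contradiction.

\smallskip
\emph{Part i.} Let $\mu=1$ and $\supp u_0\subset B(0,R-4)$. Let $\ell_0$ be the free wave with data $(u_0,0)$. The waves $V_k-\check V_k$ can only produce a force that is odd in time. So we first make the even part small by means of a potential, and then generate that potential with a large odd part.

\emph{Step 1: the potential.} Let $0<\delta<1$. Choose a smooth nonincreasing function $\zeta$ on $[0,1]$ that equals $1$ near $0$ and $-\delta$ near $1$. Choose it concave where it is positive, convex where it is negative, and affine with nonzero slope near its only zero. Then $\kappa=-\zeta''/\zeta$ is smooth, nonnegative, and compactly supported in $(0,1)$.

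Take $\chi_1\in C_c^\infty$, nonnegative, supported in $B(0,R-3)$, and equal to $1$ on $\supp u_0$. For $0<T<1$ put
$$
P(t,x)=T^{-2}\kappa(t/T)\chi_1(x)\ge0.
$$
We claim that, for suitable $\delta$ and $T$, the equation
\begin{equation}\label{eeq}
e=\ell_0-K(Pe+f(e))
\end{equation}
has a continuous solution on $t\ge0$, supported in $\Gamma_R$, with $|e|\le Cw$. Picard iteration in $L^\infty$ gives a local solution, which continues for as long as it is bounded.

Let $\bar e=\zeta(t/T)u_0(x)$ for $t\le T$. For $t\ge T$, let $\bar e$ be the free wave with data $(-\delta u_0,0)$ at time $T$. Then $\bar e$ is $C^1$ and piecewise smooth, and
$$
\Box\bar e+P\bar e=-F,\qquad F:=\one_{t\le T}\,\zeta(t/T)\Delta u_0.
$$
Hence $d=e-\bar e$ satisfies $d=K(F-Pd-f(e))$. For $t\le T$, as long as $\|d\|_{L^\infty}\le1$,
$$
\|d(t)\|_{L^\infty}\le CT^2+C_\delta T^{-1}\int_0^t\|d(t')\|_{L^\infty}dt'.
$$
By Gronwall's inequality, if $T$ is small then $|d|\le C_\delta T^2$ on all of $[0,T]$. Consequently $|F-Pd-f(e)|\le C_\delta$ there. For $t\ge T$, (\ref{Kbound}) now gives
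$$
|e|\le(C\delta+C_\delta T)w+K(\one_{t>T}|e|^{N+1}),
$$
with $C$ independent of $\delta$ and $T$. By Lemma \ref{kernel}, the quantity $n(t)=\sup_{T\le t'\le t}\|e(t')\|_{L^\infty}/w(t')$ obeys
$$
n\le C\delta+C_\delta T+Cn^{N+1},\qquad n(T)\le C\delta+C_\delta T.
$$
Fix $\delta$ small and then $T$ small. By continuity $n$ stays bounded, which proves the claim.

\emph{Step 2: the odd part.} Define $v(t,x)\ge0$ by $H(e,v)=|e|^N+P$. By the properties of $H$, the function $v$ is well defined and continuous, and it vanishes where $P$ does. Equation (\ref{eeq}) becomes $e=\ell_0-K(eH(e,v))$.

Choose $M$ so that $|e|+\|v\|_{L^\infty}\one_{t\le1}+\one_{t\le1}\le Mw$, and let $\epsilon_0$ be given by Proposition \ref{removal} for $R$ and $M$. Take a smooth $\tilde v$, compactly supported in $(0,1)\times B(0,R-2)$, with $|\tilde v-v|\le1$. By (\ref{Kbound}), we can take it so close to $v$ that
$$
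\big|K\big(eH(e,\tilde v)-eH(e,v)\big)\big|\le\epsilon_0w/2.
$$
Set
$$
S=\Box\tilde v+\tfrac12\big(f(e+\tilde v)-f(e-\tilde v)\big),\qquad z^\pm=\tilde v\pm e.
$$
Then $S$ is continuous, $\supp S\subset\supp\tilde v$, and $D(S)\subset B(0,R-1)$. Using $\tilde v=K\Box\tilde v$ and (\ref{H}), we find
$$
z^\pm\mp\ell_0-K(S-f(z^\pm))=\pm K\big(eH(e,\tilde v)-eH(e,v)\big).
$$

\emph{Step 3: conclusion.} Let $V_k$ be the wave associated with $S$. For large $k$, Proposition \ref{removal} applies to each of $z^\pm$, with $\epsilon=\epsilon_0$ and $\ell=\pm\ell_0-\check V_k$. It gives dispersive forward solutions $u^\pm$ with data $(\pm u_0,u_1)$, where $u_1=2\partial_tV_k(0)$.

Put $u(t)=u^+(t)$ for $t\ge0$ and $u(t)=-u^-(-t)$ for $t\le0$. Since $f$ is odd, both halves solve (\ref{eq}), and both have data $(u_0,u_1)$. By uniqueness, $u$ is a dispersive eternal solution.
\end{proof}

\begin{thebibliography}{BeSo2}
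\bibitem[AgSa]{AS} A.\ Agrachev, A.\ Sarychev, \emph{Navier--Stokes equations: controllability by means of low modes forcing}, J.\ Math.\ Fluid Mech.\ 7 (2005), pp.\ 108--152.
\bibitem[BeSo1]{BS1} M.\ Beceanu, A.\ Soffer, \emph{Large outgoing solutions to supercritical wave equations}, arXiv:1601.06335.
\bibitem[BeSo2]{BS2} M.\ Beceanu, A.\ Soffer, \emph{A positivity criterion for the wave equation and global existence of large solutions}, arXiv:1605.07713.
\bibitem[BeTa]{BT} I.\ Bejenaru, T.\ Tao, \emph{Sharp well-posedness and ill-posedness results for a quadratic non-linear Schr\"odinger equation}, J.\ Funct.\ Anal.\ 233 (2006), pp.\ 228--259.
\bibitem[BuTz]{BuTz} N.\ Burq, N.\ Tzvetkov, \emph{Random data Cauchy theory for supercritical wave equations I: local theory}, Invent.\ Math.\ 173 (2008), pp.\ 449--475.
\bibitem[CIP]{CIP} M.\ Cadiot, A.\ D.\ Ionescu, S.\ Palasek, \emph{Finite-time blow-up for the real-valued defocusing energy-supercritical NLW}, arXiv:2610.06678.
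\bibitem[CaRa]{CR} R.\ Carles, J.\ Rauch, \emph{Focusing of spherical nonlinear pulses in $\R^{1+3}$, II. Nonlinear caustic}, Rev.\ Mat.\ Iberoamericana 20 (2004), pp.\ 815--864.
\bibitem[CiMu]{CM} D.\ Cioranescu, F.\ Murat, \emph{Un terme \'etrange venu d'ailleurs}, Coll\`ege de France Seminar, Vol.\ II, Pitman, 1982, pp.\ 98--138.
\bibitem[DeSz]{DS} C.\ De Lellis, L.\ Sz\'ekelyhidi Jr., \emph{High dimensionality and h-principle in PDE}, arXiv:1609.03180.
\bibitem[DWZ]{DWZ} S.\ Dong, Z.\ Wyatt, J.\ Zhao, \emph{Global dynamics of a supercritical wave equation in a large data regime}, arXiv:2605.15662.
\bibitem[Gri]{Gri} M.\ Grillakis, \emph{Regularity and asymptotic behaviour of the wave equation with a critical nonlinearity}, Ann.\ of Math.\ 132 (1990), pp.\ 485--509.
\bibitem[Joh]{John} F.\ John, \emph{Blow-up of solutions of nonlinear wave equations in three space dimensions}, Manuscripta Math.\ 28 (1979), pp.\ 235--268.
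\bibitem[KeMe]{KM} C.\ Kenig, F.\ Merle, \emph{Nondispersive radial solutions to energy supercritical non-linear wave equations, with applications}, Amer.\ J.\ Math.\ 133 (2011), pp.\ 1029--1065.
\bibitem[KiVi]{KV} R.\ Killip, M.\ Visan, \emph{The defocusing energy-supercritical nonlinear wave equation in three space dimensions}, arXiv:1001.1761.
\bibitem[KrSc]{KS} J.\ Krieger, W.\ Schlag, \emph{Large global solutions for energy supercritical nonlinear wave equations on $\R^{3+1}$}, arXiv:1403.2913.
\bibitem[Lev]{Lev} H.\ A.\ Levine, \emph{Instability and nonexistence of global solutions to nonlinear wave equations of the form $Pu_{tt}=-Au+\mathcal F(u)$}, Trans.\ Amer.\ Math.\ Soc.\ 192 (1974), pp.\ 1--21.
\bibitem[LOY]{LOY} J.\ Luk, S.-J.\ Oh, S.\ Yang, \emph{Solutions to the Einstein-scalar-field system in spherical symmetry with large bounded variation norms}, arXiv:1605.03893.
\bibitem[SWZ]{SWZ} F.\ Shao, D.\ Wei, Z.\ Zhang, \emph{On blow-up for the supercritical defocusing nonlinear scalar wave equation}, arXiv:2610.19757.
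\bibitem[Sog]{Sog} C.\ D.\ Sogge, \emph{Lectures on Non-Linear Wave Equations}, 2nd ed., International Press, 2008.
\end{thebibliography}

\end{document}
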